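# Fourier multipliers based on real analytic functions: a converse to the Marcinkiewicz theorem

Claude

*Autonomous unpublished manuscript*

## 1. Background and Theorem Statements

This paper determines, in every dimension, which bounded functions built from real analytic functions are Fourier multipliers of $L^p$ for some $p\ne2$. Up to affine changes of variable and finite sums, the only examples are those supplied by the Marcinkiewicz theorem and interpolation. We also show that boundedness for all $1<p<\infty$ is equivalent to an estimate on convolution kernels. In the plane we find the range of $p$ apart from its endpoints.

Call a subset of $\mathbb R^k$ *tame* if it is definable in the structure $\mathbb R_{\rm an}^{\mathbb R}$ of [Mi]. This means that it is obtained by finitely many Boolean operations, products and projections from semialgebraic sets, graphs of the real powers $s^\gamma$ on $(0,\infty)$, and graphs of real analytic functions restricted to compact cubes. A real or complex function is tame if its graph is. A family is tame if it is jointly tame in its variables and parameters.

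Rational, semialgebraic and globally subanalytic functions are tame. So are the functions
$$\chi_E(x,y)\prod_i|f_i(x,y)|^{\gamma_i},\tag{1.1}$$
restricted to a small square, whose convolution kernels were estimated by Greenblatt [G]. Here the $f_i$ are real analytic and $E$ is bounded by analytic curves. A smooth nonvanishing amplitude does not affect the local multiplier properties of (1.1).

Throughout, $n\ge2$ and $m$ is a bounded tame function on $\mathbb R^n$. We write $U$ for the open set of points near which $m$ is continuous; its complement has measure zero. The operator with multiplier $G$ is $T_G$, and $M_p$ is the space of $L^p$ multipliers.

Fefferman [F] showed that the indicator function of the ball lies in $M_p$ only for $p=2$. Smooth rational functions can fail as well. Littman, McCarthy and Rivière [LMR] gave examples for $p$ far from $2$. Kenig and Tomas [KT] gave examples for every $p\neq2$, and related the invertibility of second order operators to the geometry of quadrics. Ruiz [Ru] treated multipliers that are constant along plane curves, and de la Salle [dS] has recently obtained a necessary regularity condition for radial multipliers. Positive results include [CaSj] and [SeZ] for Bochner–Riesz multipliers in the plane, and [CSe] for homogeneous multipliers. These works concern particular families of symbols. We know of no earlier characterization covering, for instance, the bounded rational functions on $\mathbb R^n$.

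Our criterion uses an index defined by arcs. For affine coordinates $x=(x_1,\dots,x_n)$ on $\mathbb R^n$, put
$$d_x(\xi,\zeta)=\max_i\left|\frac{x_i(\zeta)}{x_i(\xi)}-1\right|.$$
A *test pair* consists of tame arcs $\xi(t),\zeta(t)$ in $U$, defined for small $t>0$, and affine coordinates $x$ such that, as $t\to0$,
$$x_i(\xi(t))\sim c_it^{w_i},\qquad d_x(\xi(t),\zeta(t))\sim ct^b.\tag{1.2}$$
We require that $c_i,c\ne0$, that $b>0$, and that $0,w_1,\dots,w_n$ be distinct. Thus $\xi(t)$ lies in no hyperplane. For each test pair, $|m(\xi(t))-m(\zeta(t))|\sim c't^a$ with $c'>0$ and $a\ge0$; we put $a=\infty$ if this difference vanishes for small $t$. Define
$$\alpha(m)=\min\Big(1,\ \inf_{\text{test pairs}}\frac ab\Big).$$
The following lemma, proved in section 2, gives the meaning of this index.

**Lemma 1.1.**

**a)** Let $0<\alpha\le1$. Then $\alpha\le\alpha(m)$ if and only if there are nonconstant affine functions $\ell_1,\dots,\ell_N$ and a constant $C$ such that
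$$|m(\xi)-m(\zeta)|\le C\max_j\left|\frac{\ell_j(\zeta)}{\ell_j(\xi)}-1\right|^\alpha\tag{1.3}$$
for all $\xi,\zeta\in U$ off the hyperplanes $\ell_j=0$.

**b)** If $a>0$ for every test pair, then $\alpha(m)>0$.

Say that a bounded function is of *Marcinkiewicz type*, with exponent $\alpha\in(0,1]$, if there are affine coordinates $x$ such that on each open orthant it is a uniformly $\alpha$-Hölder function of $(\log|x_1|,\dots,\log|x_n|)$. Our main result is the following.

**Theorem 1.2.** For a bounded tame function $m$ on $\mathbb R^n$, the following are equivalent.

**a)** $m\in M_p$ for some $p\ne2$.

**b)** $\alpha(m)>0$.

**c)** $m$ is almost everywhere a finite sum of functions of Marcinkiewicz type.

When these hold, $m\in M_p$ for $|\frac1p-\frac12|<\frac{\alpha(m)}{2n}$.

Some restriction on $m$ is needed, since $e^{i\xi_1}$ satisfies a) but not c).

Next, fix $\phi\in C_c^\infty(\mathbb R^n)$ equal to $1$ near the origin. For an invertible affine map $A$, let $K_A$ be the convolution kernel of $\phi\cdot(m\circ A)$.

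**Theorem 1.3.** A bounded tame function $m$ on $\mathbb R^n$ lies in $M_p$ for all $1<p<\infty$ if and only if
$$\sup_A\|K_A\|_{L^p}<\infty\tag{1.4}$$
for every $p>1$.

In the plane the index determines the range of exponents. This applies in particular to every bounded function (1.1).

**Theorem 1.4.** Let $n=2$, $\alpha(m)>0$ and $1<p<\infty$. Then $m\in M_p$ if $|\frac1p-\frac12|<\frac14+\frac{\alpha(m)}2$, and $m\notin M_p$ if $|\frac1p-\frac12|>\frac14+\frac{\alpha(m)}2$.

We do not decide the case of equality. Nor do we find the exact range when $n\ge3$, a problem which contains the Bochner–Riesz conjecture.

For differential operators with constant coefficients, in any number of variables, we obtain the following.

**Corollary 1.5.** Let $P\not\equiv0$ and $Q$ be polynomials on $\mathbb R^n$. The estimate
$$\|Q(D)u\|_p\le C\|P(D)u\|_p,\qquad u\in C_c^\infty(\mathbb R^n),\tag{1.5}$$
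holds for some $2<p<\infty$ if and only if $Q/P$ is bounded and $\alpha(Q/P)>0$. If the coefficients are algebraic numbers, an algorithm decides whether this is so.

Two examples show how the index is used. On $\mathbb R^3$ consider the smooth function
$$\big(1+(\xi_2-\xi_1^2)^2+(\xi_3-3\xi_1\xi_2+2\xi_1^3)^2\big)^{-1}.$$
It equals $1$ at $(t^{-1},t^{-2},t^{-3})$ and $\frac12$ at $(t^{-1},t^{-2},t^{-3}+1)$. These arcs form a test pair with $a=0$, so the function lies in $M_p$ only for $p=2$.

Next, for an integer $k\ge3$ and $0<s\le k-2$, let
$$m(x,y)=\chi_{[-1,1]^2}(x,y)\,|x|^{k+s}\big((y-x^2)^2+x^{2k}\big)^{-1/2}.$$
Inside the square, $|m|\le|x|^s$ and $|x\partial_xm|+|y\partial_ym|\lesssim|x|^{s+2-k}$. So (1.3) holds with $\alpha=s/(k-2)$ and the functions $x,y,x\pm1,y\pm1$. The pair $(t,t^2)$, $(t,t^2+t^k)$ shows that $\alpha(m)=s/(k-2)$. The threshold in Theorem 1.4 is therefore $\frac14+\frac s{2k-4}$.

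## 2. Tame functions and some consequences

Any set or function defined from tame ones by a first order formula, such as a supremum or a limit, is tame. We use the following standard facts; see [Mi] and [DM, §§4–5].

**(T1)** A tame function is real analytic off a closed tame null set, which is finite in one variable. The members of a tame family of subsets of $\mathbb R$ are unions of boundedly many points and intervals. A bounded tame family of functions of one variable has uniformly bounded variation. The members of a tame family of subsets of a square are, up to null sets, disjoint unions of boundedly many regions between two graphs, each of a convex or concave function.

**(T2)** From a tame family of nonempty sets one can choose one point of each set, depending tamely on the parameter.

**(T3)** For a tame family $f_\sigma(t)$ there is a finite set $D\subset\mathbb R$ with the following property. For each $\sigma$, either $f_\sigma(t)=0$ for small $t>0$, or $f_\sigma(t)\sim ct^d$ with $c\ne0$ and $d\in D$. In the second case $t^kf_\sigma^{(k)}(t)/f_\sigma(t)\to d(d-1)\cdots(d-k+1)$.

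Given affine coordinates $x$, put $x_0=1$. Call $\xi$ *$\epsilon$-spread* for $x$ if the numbers $|x_0(\xi)|,\dots,|x_n(\xi)|$ are nonzero and the ratio of any two is at most $\epsilon$ or at least $1/\epsilon$.

**Lemma 2.1.** Suppose a number $0<\epsilon_x<1$ is given for each affine coordinate system $x$. Then there are finitely many systems such that every point outside a finite union of hyperplanes is $\epsilon_x$-spread for one of them.

**Proof.** If not, some ultrafilter on $\mathbb R^n$ contains the complement of every hyperplane and the complement of every set of $\epsilon_x$-spread points. Along it, the ratio of any two nonzero affine functions has a limit in $[-\infty,\infty]$.

For $\ell\neq0$, the affine functions $\ell'$ with $\lim|\ell'/\ell|<\infty$ form a vector space. Those with $\lim\ell'/\ell=0$ form a subspace of codimension one in it. These spaces are totally ordered by inclusion, so they form a complete flag in the $(n+1)$-dimensional space of affine functions.

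Choose one function from each layer of the flag, taking the constant $1$ from its own layer. This gives a coordinate system $x$ for which all the ratios $|x_i/x_j|$, $i\ne j$, tend to $0$ or $\infty$. Its set of $\epsilon_x$-spread points then belongs to the ultrafilter, a contradiction. ∎

**Proof of Lemma 1.1.** **a)** Along a test pair, each nonzero affine function is asymptotic to a single term of its expansion in $x_0,\dots,x_n$. So the right side of (1.3) is $O(t^{\alpha b})$, and (1.3) implies $\alpha\le\alpha(m)$.

Conversely, let $\alpha\le\alpha(m)$ and fix $x$. We claim that for some $\epsilon>0$,
$$|m(\xi)-m(\zeta)|\le\epsilon^{-1}d_x(\xi,\zeta)^\alpha$$
whenever $\xi,\zeta\in U$, $\xi$ is $\epsilon$-spread and $d_x(\xi,\zeta)\le\epsilon$. Otherwise (T2) gives tame arcs violating this with $\epsilon=t$. By (T3) they form a test pair with $a<\alpha b$, which is impossible.

Now apply Lemma 2.1. Let the $\ell_j$ be the coordinate functions of the finitely many systems, together with equations for the exceptional hyperplanes. Then (1.3) holds when the maximum in it is small. Otherwise it holds because $m$ is bounded.

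**b)** Let $\omega_x(\epsilon,h)$ be the supremum of $|m(\xi)-m(\zeta)|$ over $\xi,\zeta\in U$ with $\xi$ $\epsilon$-spread and $d_x(\xi,\zeta)\le h$. By (T2) and (T3), the hypothesis of b) is equivalent to
$$\lim_{\epsilon\to0}\omega_x(\epsilon,\epsilon)=0\quad\text{for every }x.\tag{2.1}$$
By Lemma 2.1, for each integer $k\geq1$ there are then a finite set $\mathcal L_k$ of affine functions and $h_k>0$ such that, for $\xi,\zeta\in U$,
$$\max_{\ell\in\mathcal L_k}|\ell(\zeta)/\ell(\xi)-1|\le h_k\quad\Longrightarrow\quad|m(\xi)-m(\zeta)|\le1/k.\tag{2.2}$$

Fix $x$. We show that $J(\epsilon)=\lim_{h\to0}\omega_x(\epsilon,h)$ vanishes for some $\epsilon>0$. If not, (T2) gives tame families $\xi(\epsilon,t),\zeta(\epsilon,t)$ in $U$ such that $\xi$ is $\epsilon$-spread, $d_x(\xi,\zeta)\le t$, and $|m(\xi)-m(\zeta)|\ge J(\epsilon)/2$.

Restrict $\epsilon$ to a short interval $(0,\epsilon_0)$. There is then a fixed ordering $\prec$ of $\{0,\dots,n\}$ such that, for $i\prec j$, the function
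$$r_{ij}(\epsilon)=\lim_{t\to0}\frac{x_i(\xi(\epsilon,t))}{x_j(\xi(\epsilon,t))}$$
is real analytic and bounded in absolute value by $\epsilon$.

For $\ell=\sum a_ix_i\neq0$, let $j$ be the last index in this ordering with $a_j\ne0$. As $t\to0$, $\ell(\xi)/x_j(\xi)$ tends to $a_j+\sum_{i\prec j}a_ir_{ij}(\epsilon)$. This is analytic in $\epsilon$ and tends to $a_j$ as $\epsilon\to0$, so it has at most countably many zeros.

Choose an $\epsilon$ that is not such a zero for any $\ell\in\bigcup_k\mathcal L_k$. For each of these $\ell$ we have $|\ell(\zeta)-\ell(\xi)|\lesssim t|x_j(\xi)|\lesssim t|\ell(\xi)|$ for small $t$. By (2.2), $J(\epsilon)\le2/k$ for all $k$, a contradiction.

So for each $x$ there is an $\epsilon_x$ with $\omega_x(\epsilon_x,h)\to0$ as $h\to0$. By (T3), $\omega_x(\epsilon_x,h)\lesssim h^{\alpha_x}$ for some $\alpha_x>0$. Lemma 2.1 now gives (1.3) with a positive exponent, and part a) finishes the proof. ∎

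**Lemma 2.2.** Suppose (1.3) holds. Then there is a finite partition of unity $1=\sum_I\pi_I$, valid almost everywhere, with the following properties. Each $\pi_I$ lies in $M_p$ for all $1<p<\infty$. Each $\pi_Im$ agrees almost everywhere with a tame function of Marcinkiewicz type with exponent $\alpha$.

**Proof.** We may assume that the gradients of the $\ell_j$ span $\mathbb R^n$. By (1.3), $m$ extends continuously from $U$ to the complement of the hyperplanes, and we use this extension. For each set $I$ of $n$ indices put
$$W_I=\frac{\det(\nabla\ell_i)_{i\in I}}{\prod_{i\in I}\ell_i},\qquad\pi_I=\frac{W_I^2}{\sum_JW_J^2}.$$
Regarded as a function of $N$ independent variables $\ell_j$, $\pi_I$ satisfies the hypotheses of the Marcinkiewicz theorem. So $\pi_I\in M_p(\mathbb R^n)$ by de Leeuw's restriction theorem [dL].

Fix $I$ with $W_I\not\equiv0$, and use the variables $y_i=\log|\ell_i|$, $i\in I$, on one orthant. For $j\notin I$, Cramer's rule gives $\partial_{y_i}\log|\ell_j|=\pm W_{I'}/W_I$, where $I'$ is $I$ with $i$ replaced by $j$. Hence
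$$|\nabla_y\log|\ell_j||\lesssim\pi_I^{-1/2}\ \text{ for all }j,\qquad|\nabla_y\pi_I^{1/2}|\lesssim1.\tag{2.3}$$
The same identity shows that $\pi_I\to0$ at any point of the orthant where some $\ell_j$ vanishes. Define $\pi_I$ and $\pi_Im$ to be zero at such points. Then $\pi_I^{1/2}$ is Lipschitz in $y$, with some constant $C_0$.

Take two points at distance $h\le1$ in the $y$ variables. If $\pi_I^{1/2}\le2C_0h$ at one of them, then $\pi_Im=O(h^2)$ at both. Otherwise $\pi_I$ is comparable to a positive constant along the segment joining them. By (1.3) and (2.3), $\pi_Im$ then changes by $O(h+\pi_I(h\pi_I^{-1/2})^\alpha)=O(h^\alpha)$. ∎

The next lemma finds a scale at which a tame function varies. Its role is like that of Zalcman's rescaling lemma [Z].

**Lemma 2.3.** Let $g_t$ be a bounded tame family of functions on $\mathbb R^n$, each continuous at $0$, and put $\mu_d(\eta)=\lim_{t\to0}g_t(t^d\eta)$. If $\mu_d$ is almost everywhere constant for every $d\ge d_0$, then $\mu_{d_0}=\lim_{t\to0}g_t(0)$ almost everywhere.

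**Proof.** We may take $g_t$ real. Let $c(d)$ be the constant value of $\mu_d$. By (T3), $|g_t(u)-g_t(0)|\le t$ for $|u|$ less than some power of $t$. So $c(d)=\lim g_t(0)$ for large $d$.

The set $\{\rho>0:g_t(\rho\eta)>\kappa\}$ has boundedly many boundary points in $(0,\infty)$, each a tame function of $(t,\eta,\kappa)$. By (T3) each is asymptotic to a positive multiple of $t^d$, with $d$ in a finite set $D$ independent of $\eta$ and $\kappa$. It suffices to show that $c(d_1)=c(d_2)$ when $d_0\le d_1<d_2$ and $(d_1,d_2)$ misses $D$.

Suppose not, and take $\kappa$ strictly between the two values. Choose $\eta$ so that $\mu_{d_i}(s\eta)=c(d_i)$ for almost every $s>0$ and $i=1,2$. Take such values $s_1$ very small and $s_2$ very large. For small $t$, the interval $[s_2t^{d_2},s_1t^{d_1}]$ then contains no boundary point. But the values of $g_t(\rho\eta)$ at its two ends lie on opposite sides of $\kappa$, a contradiction. ∎

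By a dyadic box we mean a product of intervals with endpoints $2^k,2^{k+1}$. The last lemma of this section says that, to a given accuracy, all sections of a tame function already occur over a few dyadic boxes.

**Lemma 2.4.** Let $M$ be a bounded tame function on $(0,\infty)^n$ that is uniformly Hölder in the variables $\log\xi_i$. Write $\xi=(\xi',\tau)$ with $\tau\in(0,\infty)^r$. For every box $Q=\prod[a_i,8a_i]$ in the $\xi'$ variables and every $0<\eta<\frac12$, there is a union $\mathcal T$ of $O(\log^r(1/\eta))$ dyadic boxes such that each $\tau$ has a $\tau^*\in\mathcal T$ with
$$\sup_{\xi'\in Q}|M(\xi',\tau)-M(\xi',\tau^*)|\le\eta.$$
The implied constant does not depend on $Q$.

**Proof.** We use induction on $r$, the case $r=0$ being trivial. Write $\tau=(s,\sigma)$ with $s>0$. Let $\Sigma_s$ be the set of functions $M(\cdot,s,\sigma)|_Q$ as $\sigma$ varies. Let $\rho(s,s')$ be the Hausdorff distance between $\Sigma_s$ and $\Sigma_{s'}$ in the supremum norm. This is a tame family of pseudometrics on $(0,\infty)$. By the Arzelà–Ascoli theorem it is totally bounded, uniformly in $Q$.

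Let $v(s)$ be the $\rho$-diameter of $[s,2s]$. Fix $0<\kappa<\frac12$, and take a $\kappa/4$-net $\{s_i\}$ whose size is bounded in terms of $\kappa$. If $v(s)\ge\kappa$, one of the functions $\rho(s_i,\cdot)$ varies by at least $\kappa/4$ on $[s,2s]$. These functions have uniformly bounded variation. So the number of nonoverlapping intervals $[s,2s]$ with $v(s)\ge\kappa$ is bounded in terms of $\kappa$ alone.

Let $R(\kappa)$ be the supremum of $s''/s'$ over all $Q$ and all intervals $[s',s'']$ on which $v\ge\kappa$. We have just shown that it is finite. It is tame, so $R(\kappa)\le\kappa^{-C}$ by (T3). The set $\{v\ge\kappa\}$ has boundedly many components. Therefore
$$\#\{k:v(2^k)\ge\kappa\}\lesssim\log(1/\kappa),\qquad\sum_{k:\,v(2^k)<\kappa}v(2^k)\lesssim\kappa\log(1/\kappa),$$
where the second bound follows by applying the first to $2^{-j}\kappa$ for $j\ge1$.

Take $\kappa=c\eta^2$ with $c$ small. Select $[1,2]$ and all intervals $[2^k,2^{k+1}]$ with $v(2^k)\ge\kappa$. Starting at any $s$ and moving toward $1$, we reach a point $s^*$ of a selected interval with $\rho(s,s^*)<\eta/2$. So $(s,\sigma)$ may be replaced by some $(s^*,\sigma_1)$ with error less than $\eta/2$.

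For each selected interval, apply the inductive hypothesis with the box $Q\times[2^k,2^{k+3}]$ and accuracy $\eta/2$. This replaces $\sigma_1$ by a point in one of $O(\log^{r-1}(1/\eta))$ dyadic boxes. ∎

## 3. Proofs of the estimates of Theorems 1.2, 1.3 and 1.4

Fix $2<q<\infty$. For a family $\mathcal F$ of multipliers, let $\mathcal R(\mathcal F)$ be the least $B$ such that
$$\Big\|\Big(\sum_i|T_{G_i}f_i|^2\Big)^{1/2}\Big\|_q\le B\,\Big\|\Big(\sum_i|f_i|^2\Big)^{1/2}\Big\|_q$$
for all finite sequences $G_i\in\mathcal F$. This quantity is subadditive under unions, sums and averages, and submultiplicative under products. We use three standard facts.

**(R1)** For a single multiplier, $\mathcal R(\{G\})\lesssim\|G\|_{M_q}$. The bound $\mathcal R$ does not increase if we translate each member by its own vector, compose all members with one invertible linear map, or pass to bounded limits in $L^1_{\rm loc}$. This is the content of Meyer's lemma in [F]. In particular, if $G$ is continuous, its sections $G(\xi',\tau)$ form a family, indexed by $\tau$, with $\mathcal R\lesssim\|G\|_{M_q}$. Indeed they are limits of $G(\xi',\tau+\epsilon\xi'')$.

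**(R2)** The indicators of boxes with sides parallel to the axes have $\mathcal R\lesssim1$. Suppose that on each orthant the members of $\mathcal F$ have derivatives of orders $0,\dots,n$ in the variables $\log|\xi_i|$ bounded by $B$. Then $\mathcal R(\mathcal F)\lesssim B$. This is the Marcinkiewicz theorem, whose proof in [S1, Ch. IV] applies to $\ell^2$-valued functions.

**(R3)** If $I$ ranges over disjoint intervals and $S_I$ has multiplier $\chi_I(\xi_1)$, then $\|(\sum_I|S_If|^2)^{1/2}\|_q\lesssim\|f\|_q$. This is Rubio de Francia's inequality [R]. It extends to $\ell^2$-valued $f$ by Khintchine's inequality.

**Proof that b) implies c), and c) implies a), in Theorem 1.2.** The first implication follows from Lemmas 1.1 and 2.2, which give summands with exponent $\alpha=\alpha(m)$.

For the second, it suffices to treat a function $M$ supported in the positive orthant such that $\Phi(y)=M(e^{y_1},\dots,e^{y_n})$ is bounded and uniformly $\alpha$-Hölder. Convolve $\Phi$ with a smooth approximate identity of product form supported in $[-\delta,\delta]^n$. Let $M_\delta$ be the corresponding function of $\xi$. Then
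$$\|M_\delta-M_{2\delta}\|_{M_2}\lesssim\delta^\alpha.\tag{3.1}$$
By (R2), $\|M_\delta-M_{2\delta}\|_{M_q}\lesssim\delta^{\alpha-n}$ for every $q<\infty$. Interpolating and summing over dyadic $\delta$ gives $M\in M_p$ when $2n|\frac1p-\frac12|<\alpha$. ∎

For the other theorems we must combine estimates on individual dyadic boxes. For isotropic dilations this was done by Carbery [C] and Seeger [Se]. We proceed one variable at a time, splitting a square function into high and low frequencies as in [GMW].

**Lemma 3.1.** Let the members $G$ of $\mathcal F$ vanish for $\xi_1<0$ and be $C^1$ in $\xi_1>0$. Let $N\ge2$ be a power of two. Let $\mathcal F_k$ consist of the functions $\chi_{[2^k,2^{k+1})}(\xi_1)G(\xi)$. Let $\mathcal F'$ consist of the sections $G(s,\xi_2,\dots,\xi_n)$, and $\mathcal F''$ of the functions $N^{-1}s\,\partial_1G(s,\xi_2,\dots,\xi_n)$, for all $s>0$. Then
$$\mathcal R(\mathcal F)\lesssim\log N\,\Big(\sup_k\mathcal R(\mathcal F_k)+\mathcal R(\mathcal F')+\mathcal R(\mathcal F'')\Big).$$

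**Proof.** Let $f=(f_i)$ and $F=(T_{G_i}f_i)$, and write $|\cdot|$ for the $\ell^2$ norm. By density we may assume that $\hat f$ meets only finitely many dyadic ranges of $\xi_1$. Put $F_k=S_{[2^k,2^{k+1})}F$. Divide each interval $[2^k,2^{k+1})$ into $N$ equal intervals $I$, and let $V_k^2=\sum_I|S_IF_k|^2$. Set
$$X=\Big\|\Big(\sum_k|F_k|^2\Big)^{1/2}\Big\|_q,\qquad Y=\Big\|\Big(\sum_kV_k^2\Big)^{1/2}\Big\|_q,\qquad Z=\Big(\sum_k\|F_k\|_q^q\Big)^{1/q}.$$
Littlewood–Paley theory gives $\|F\|_q\lesssim X$ and $Z\lesssim\sup_k\mathcal R(\mathcal F_k)\|f\|_q$.

On an interval $I$ with left endpoint $s_I$, write $G_i$ as its section at $s_I$ plus the integral of $\partial_1G_i$ from $s_I$ to $\xi_1$. Minkowski's inequality and (R3) then give
$$Y\lesssim(\mathcal R(\mathcal F')+\mathcal R(\mathcal F''))\|f\|_q.$$

Expand $|F_k|^2=\sum_{I,I'}\langle S_IF_k,S_{I'}F_k\rangle$. The terms with $I,I'$ equal or adjacent contribute at most $3V_k^2$ in absolute value. Let $h_k$ be the sum of the other terms. Then $|h_k|\le|F_k|^2+3V_k^2$, and $h_k$ has its spectrum in $2^k/N\le|\xi_1|\le2^k$.

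Split the integers $k$ into $O(\log N)$ residue classes within which these spectra are separated. The Littlewood–Paley inequality in $L^{q/2}$ gives
$$X^2\lesssim Y^2+\log N\,\Big\|\Big(\sum_k|h_k|^2\Big)^{1/2}\Big\|_{q/2}\lesssim\log N\,(Y^2+XZ).$$
In the last step we used $\sum_k|F_k|^4\le\sup_k|F_k|^2\sum_k|F_k|^2$. Hence $X\lesssim\log N\,(Y+Z)$. ∎

Products and quotients of vectors are taken coordinatewise from now on.

**Lemma 3.2.** Let $M$ be as in Lemma 2.4, extended by zero to $\mathbb R^n$. Suppose that for every $\beta\in C_c^\infty((0,\infty)^n)$,
$$\sup_{a\in(0,\infty)^n}\|\beta(\xi)M(a\xi)\|_{M_q}<\infty.\tag{3.2}$$
Then $M\in M_p$ for $2\le p<q$.

**Proof.** Let $\delta<1/10$ and $L=\log(1/\delta)$. By (3.1) and interpolation, it suffices to show that $\|M_\delta\|_{M_q}\lesssim L^{2n}$.

Apply Lemma 3.1 in each variable in turn, with $N\approx\delta^{-n-1}$. Each family $\mathcal F''$ that occurs has $\mathcal R\lesssim1$ by (R2). At the end, every variable has either been restricted to a dyadic interval or been frozen. So it suffices to prove
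$$\mathcal R\{\chi_Q(\xi')M_\delta(\xi',\tau):\tau\in(0,\infty)^r\}\lesssim L^n\tag{3.3}$$
for each splitting $\xi=(\xi',\tau)$ of the variables and each dyadic box $Q$ in $\xi'$.

The mollification in $\tau$ is an average. We may therefore replace $M_\delta$ in (3.3) by $M'_\delta$, which is mollified only in $\xi'$. Enlarge each side $[2^k,2^{k+1}]$ of $Q$ to $[2^{k-1},2^{k+2}]$, and call the resulting box $Q^*$. Apply Lemma 2.4 to $Q^*$ with $\eta=\delta^n$.

By (R2), the functions $\chi_Q(\xi')(M'_\delta(\xi',\tau)-M'_\delta(\xi',\tau^*))$ have $\mathcal R\lesssim1$. So we may restrict $\tau$ to $O(L^n)$ dyadic boxes $B$.

On $Q^*\times B$, $M$ agrees by (3.2) with a continuous multiplier $\widetilde M$ whose $M_q$ norm is $O(1)$. For $\tau\in B$, the function $\chi_Q(\xi')M'_\delta(\xi',\tau)$ is an average over $y$ of $\chi_Q(\xi')\widetilde M(e^{-y}\xi',\tau)$. For fixed $y$, these functions have $\mathcal R\lesssim1$ by (R1) and (R2). Adding over the boxes $B$ proves (3.3). ∎

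**Proof of sufficiency in Theorem 1.3.** Lemma 4.2 below shows that (1.4) implies $\alpha=\alpha(m)>0$. Let $M$ be the restriction of one of the functions $\pi_Im$ of Lemma 2.2 to an orthant of its coordinate system. After an affine change of variables this is the positive orthant.

Put $g(\xi)=\beta(\xi)M(a\xi)$. These functions are uniformly $\alpha$-Hölder. Their kernels are uniformly in $L^p$ for every $p>1$, by (1.4) and because $\pi_I\in M_p$. Write $g=\sum_{j\ge0}g_j$ by cutting off the kernel smoothly at distance $2^j$ from the origin. Hölder continuity gives the first of the bounds
$$\|g_j\|_{M_2}\lesssim2^{-j\alpha},\qquad\|g_j\|_{M_\infty}\lesssim2^{jn/p'},$$
and Hölder's inequality gives the second.

Given $q<\infty$, take $p$ close enough to $1$ and interpolate. This gives (3.2). Lemma 3.2 and duality finish the proof. ∎

In the plane we need one more local estimate. Its $L^4$ part is a variant of results of Córdoba [Co] and Seeger and Ziesler [SeZ], and uses their method. Let $\varphi\in C_c^\infty(\mathbb R^2)$ have integral one, and put $\varphi_j(u)=2^{2j}\varphi(2^ju)$.

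**Lemma 3.3.** Let $g$ range over a bounded tame family of functions supported in a fixed square. For $4\le q<\infty$ and $\epsilon>0$,
$$\|g*\varphi_j\|_{M_q}\lesssim2^{j(\frac12-\frac2q+\epsilon)}.$$

**Proof.** By (T1), $\|g(\cdot+z)-g\|_2^2\lesssim|z|$. So the kernel of $g$ has $L^2$ norm $O(R^{-1/2})$, and hence $L^1$ norm $O(R^{1/2})$, on $R\le|x|\le2R$. Therefore $\|g*\varphi_j\|_{M_\infty}\lesssim2^{j/2}$. By interpolation it remains to treat $q=4$.

Write $g$ as an integral of indicators of level sets and use (T1). After reflections, we may assume that $g$ is the indicator of $\{u_1\in J,\ 0<u_2<\gamma(u_1)\}$, with $\gamma$ bounded and concave.

Let $\gamma_l$ be the piecewise linear interpolant of $\gamma$ on $2^l$ equal subintervals of $J$. The region between $\gamma_{2j}$ and $\gamma$ has area $O(2^{-2j})$, so after convolution with $\varphi_j$ it has $M_4$ norm $O(1)$. The region under $\gamma_0$ is a trapezoid. The region between $\gamma_l$ and $\gamma_{l+1}$ is a union of open triangles $\Delta_i$, one over each subinterval $J_i$. It suffices to show that $\|\sum_i\chi_{\Delta_i}\|_{M_4}\lesssim2^{l\epsilon}$, where $i$ runs over the integers of one parity.

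We claim that the sets $\Delta_i+\Delta_{i'}$ are disjoint for distinct unordered pairs. Suppose $a+d=b+c$, where the four points lie in these triangles and $a_1\le b_1\le c_1\le d_1$. Then $b_1-a_1=d_1-c_1$, so $a,b$ share a triangle exactly when $c,d$ do. If they do not, the intervals containing $b_1$ and $c_1$ lie between $a_1$ and $d_1$. Then $b$ and $c$ lie above the chord of $\gamma$ over $[a_1,d_1]$, while $a$ and $d$ lie below it. This contradicts $a+d=b+c$ and proves the claim.

Plancherel's theorem now gives
$$\Big\|\sum_iT_{\chi_{\Delta_i}}f\Big\|_4\lesssim\Big\|\Big(\sum_i|T_{\chi_{\Delta_i}}S_{J_i}f|^2\Big)^{1/2}\Big\|_4.\tag{3.4}$$
The indicators of any $N\geq2$ half-planes have $\mathcal R\lesssim N^\epsilon$ on $L^4$. To see this, use the inequality $\int|Hf|^2w\le C_r\int|f|^2(\mathcal Mw^r)^{1/r}$ of [CoF], where $H$ and $\mathcal M$ are the Hilbert transform and maximal operator in one direction and $r>1$. The maximal operator over $N$ directions has norm $O(\log N)$ on $L^2$ by [Ka], and trivially $O(N)$ on $L^{3/2}$. Interpolate and take $r$ close to $1$.

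Each triangle is an intersection of three half-planes. So by (R3), the right side of (3.4) is $O(2^{l\epsilon}\|f\|_4)$. ∎

**Proof of the positive part of Theorem 1.4.** Let $\alpha=\alpha(m)$, and take $M$ from Lemma 2.2 as before. Let $g(\xi)=\beta(\xi)M(a\xi)$, where $\beta$ is now a tame Lipschitz cutoff with compact support in the open quadrant. We have
$$g=g*\varphi_0*\varphi_0+\sum_{j\ge1}\int(\varphi_j-\varphi_{j-1})(z)\,\big[(g(\cdot-z)-g)*(\varphi_j+\varphi_{j-1})\big]\,dz.$$
The functions $|z|^{-\alpha}(g(\cdot-z)-g)$ form a bounded tame family. By Lemma 3.3, the $j$th term has $M_q$ norm $O(2^{j(\frac12-\frac2q-\alpha+\epsilon)})$.

Every smooth cutoff is supported where some such $\beta$ equals $1$. So (3.2) holds whenever $q\ge4$ and $\frac12-\frac2q<\alpha$. Lemma 3.2 and duality give the stated range. ∎

## 4. Proofs of the necessity statements

We begin with Fefferman's argument [F] for an arbitrary profile. The Besicovitch construction is the one in [Ke].

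**Lemma 4.1.** Let $\psi$ be a bounded, continuous, nonconstant function on $\mathbb R$, and let $2<q<\infty$. The multipliers $\psi(\eta_2-\sigma\eta_1)$, $\sigma\in\mathbb R$, have $\mathcal R=\infty$ on $L^q(\mathbb R^n)$.

**Proof.** Testing on product functions, we may take $n=2$. Since $\psi$ is not a polynomial, its kernel is not supported at the origin. So there are disjoint compact intervals $I,I'$ and $g\in C_c^\infty(I)$ with $|T_\psi g|\ge1$ on $I'$. The multiplier $\psi(\eta_2-\sigma\eta_1)$ sends $g(z_2)\chi(z_1+\sigma z_2)$ to $(T_\psi g)(z_2)\chi(z_1+\sigma z_2)$.

Let $\theta=\theta(z_2)$ be the affine function mapping $I'$ onto $[0,1]$ and $I$ into $[1+\kappa,\infty)$ for some $\kappa>0$. For $e\in\{0,1\}^N$ put
$$L_e(z_2)=\sum_{k=1}^Ne_k2^{-k}(\theta-k/N),$$
and let $\chi_e$ be the indicator of the strip $|z_1-L_e(z_2)|\le2^{-N}$.

For $z_2\in I$, the factors $\theta-k/N$ decrease in $k$ and are at least $\kappa$. So the numbers $L_e(z_2)$ are $\kappa2^{-N}$-separated. The functions $f_e=g(z_2)\chi_e$ therefore satisfy $\|(\sum_e|f_e|^2)^{1/2}\|_q\lesssim1$.

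For $\theta\in[(j-1)/N,j/N]$, the terms of $L_e$ with $k\ge j$ total $O(2^{-j}/N)$, and the earlier terms take at most $2^j$ values. The union of the strips thus has a cross section of measure $O(1/N+2^{j-N})$. Hence its part over $I'$ has area $O(1/N)$.

On the other hand, $\int_{z_2\in I'}\sum_e\chi_e\approx1$. Hölder's inequality gives $1\lesssim N^{-(1-2/q)}\mathcal R^2$ for every $N$. ∎

**Proof that a) implies b) in Theorem 1.2.** By duality and interpolation, $m\in M_q$ for some $2<q<\infty$. Suppose $\alpha(m)=0$. By Lemma 1.1b) there is a test pair with $a=0$. We work in its coordinates. Then $m(\xi(t))$ and $m(\zeta(t))$ have different limits.

*Step 1: a nonconstant limit.* Put
$$\mu_d(\eta)=\lim_{t\to0}m\big(\xi(t)(1+t^d\eta)\big),$$
and define $\tilde\mu_d$ in the same way from $\zeta$. The convergence is bounded and pointwise, and so also holds in $L^1_{\rm loc}$.

For $d=b/2$ we have $\zeta(t)(1+t^d\eta)=\xi(t)(1+t^dA_t\eta)$, with affine maps $A_t$ tending to the identity. So $\mu_{b/2}=\tilde\mu_{b/2}$ almost everywhere. By Lemma 2.3, some $\mu_d$ or $\tilde\mu_d$ with $d\ge b/2$ is not almost everywhere constant. The two arcs have the same leading terms, so we may assume that it is $\mu=\mu_d$. Write $G_t(\eta)=m(\xi(t)(1+t^d\eta))$.

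*Step 2: invariance.* Let $w=(w_1,\dots,w_n)$. Fix $\tau\in\mathbb R$ and put $t'=t(1+\tau t^d)$. By (T3),
$$\xi_i(t')/\xi_i(t)=1+\tau w_it^d+o(t^d).$$
Hence $G_{t'}=G_t\circ A_t$ with affine maps satisfying $A_t\eta\to\eta+\tau w$. Letting $t\to0$ gives $\mu(\eta+\tau w)=\mu(\eta)$ almost everywhere.

*Step 3: a family of limits.* For fixed $t$, the functions $m(\xi(st)+t^d\xi(t)\eta)$, $s>0$, come from translates of $m$ by a single linear change of variables. Such a function equals
$$G_{st}\big(s^{-d}\,\xi(t)\eta/\xi(st)\big).$$
Let $W$ be the diagonal matrix with entries $w_i$. Letting $t\to0$ and using (R1), we obtain
$$\mathcal R\{\mu(s^{-W-d}\eta):s>0\}<\infty.\tag{4.1}$$
Replacing $\mu$ by its convolution with a test function preserves (4.1), since this averages translates. So we may assume that $\mu$ is smooth, Lipschitz, nonconstant, and invariant in the direction $w$.

*Step 4: reduction to one variable.* The space $V=\{v:\partial_v\mu\equiv0\}$ is a proper subspace containing $w$. Since the $w_i$ are distinct and nonzero, the vectors $w,Ww,\dots,W^{n-1}w$ span $\mathbb R^n$. So there is a $v_1\in V$ with $v_2=Wv_1\notin V$. Extend $v_1,v_2$ to a basis $v_1,\dots,v_n$. Choose $\eta_0$ so that $\psi(u)=\mu(\eta_0+uv_2)$ is nonconstant.

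By (4.1) and (R1), the families
$$\Big\{y\mapsto\mu\Big(\eta_0+e^{-\sigma\epsilon(W+d)}\Big(\epsilon^{-1}y_1v_1+y_2v_2+\epsilon\sum_{i\ge3}y_iv_i\Big)\Big):\sigma\in\mathbb R\Big\}$$
have $\mathcal R$ bounded independently of $\epsilon>0$. For fixed $\sigma$ and $y$, the argument of $\mu$ is
$$\eta_0+(\epsilon^{-1}-\sigma d)y_1v_1+(y_2-\sigma y_1)v_2+O(\epsilon).$$
Since $\mu$ is invariant in the direction $v_1$, the functions converge to $\psi(y_2-\sigma y_1)$ as $\epsilon\to0$. This contradicts Lemma 4.1, and Theorem 1.2 is proved. ∎

**Lemma 4.2.** If (1.4) holds for some $p>1$ with $p'>n^2$, then $\alpha(m)\ge\frac1n-\frac n{p'}$.

**Proof.** Take a test pair with $a<\infty$ and work in its coordinates. For $1\le s\le2$ put
$$\gamma_t(s)=\xi(st)/\xi(t),\qquad\tilde\gamma_t(s)=\zeta(st)/\xi(t).$$
By (T3), both curves converge with all derivatives to $(s^{w_1},\dots,s^{w_n})$, and $\|\gamma_t-\tilde\gamma_t\|_{C^1}\lesssim t^b$. The first $n$ derivatives of the limit curve are linearly independent, because the $w_i$ are distinct and nonzero. Let
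$$g_t(z)=\int_1^2\big(e^{-iz\cdot\gamma_t(s)}-e^{-iz\cdot\tilde\gamma_t(s)}\big)\,ds.$$

We apply the Van der Corput lemma [S2, Ch. VIII]. For $|z|\le t^{-b}$ we use the amplitude $1-e^{iz\cdot(\gamma_t-\tilde\gamma_t)}$, and for larger $z$ we treat the two terms separately. This gives
$$|g_t(z)|\lesssim\min(1,t^b|z|)\,(1+|z|)^{-1/n},\qquad\text{so}\qquad\|g_t\|_{p'}\lesssim t^{b(\frac1n-\frac n{p'})}.$$

Choose $R$ so large that $\phi(u/R)=1$ near both curves. By (1.4), the kernels $K_t$ of $\phi(u/R)m(\xi(t)u)$ are bounded in $L^p$. These multipliers are continuous near the curves. Mollifying them and passing to the limit gives
$$t^a\approx\Big|\int_1^2\big(m(\xi(st))-m(\zeta(st))\big)\,ds\Big|\lesssim\|K_t\|_p\|g_t\|_{p'}\lesssim t^{b(\frac1n-\frac n{p'})}.$$
Hence $a/b\ge\frac1n-\frac n{p'}$. ∎

**Completion of the proofs of Theorems 1.3 and 1.4.** The kernel $K_A$ is $T_{m\circ A}$ applied to the inverse Fourier transform of $\phi$. Since $\|m\circ A\|_{M_p}=\|m\|_{M_p}$, the condition $m\in M_p$ implies (1.4). This is the necessity in Theorem 1.3.

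When $n=2$, $1<p<\frac43$ and $m\in M_p$, Lemma 4.2 then gives $\alpha(m)\ge\frac2p-\frac32$. By duality this is the negative part of Theorem 1.4. ∎

**Proof of Corollary 1.5.** For $2<p<\infty$, the space $P(D)C_c^\infty$ is dense in $L^p$. Indeed, a function in $L^{p'}$ that annihilates it has a Fourier transform in $L^p$ supported in a null set, and so vanishes.

Thus (1.5) says that $P(D)u\mapsto Q(D)u$ extends to a bounded translation invariant operator on $L^p$. This is equivalent to $Q/P\in M_p$, and Theorem 1.2 applies.

Finally, $\alpha(m)>0$ is equivalent to (2.1). For $m=Q/P$, both (2.1) and the boundedness of $m$ are first order statements about the ordered field of real numbers. They are therefore decidable by Tarski's theorem [T]. ∎
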